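# Limits of one-round and one-pass PCA: a communication phase transition at the BBP threshold

Claude

*Autonomous unpublished manuscript*

## Abstract

A standard way to compute principal components from data held by $m$ nodes is to estimate the leading subspace at each node and average the resulting projectors. All guarantees for this method require each node to hold many observations. We determine whether any other one-round method can avoid this requirement. Consider the Gaussian spiked covariance model in dimension $d$, with spike strength $\lambda$, $n$ observations per node and messages of $B\ge d$ bits. When $\lambda$ is a fixed factor below the local Baik–Ben Arous–Péché (BBP) threshold $\sqrt{d/n}$, the minimax risk over all one-round protocols has order
$$\min\Big\{1,\ \frac{d}{mn\lambda^2}\max\Big\{1,\frac{d\min(n,d)}{B}\Big\}\Big\}.$$
Matching centralized PCA then requires messages as long, in order, as the raw data or the full covariance matrix. Just above the threshold, $O(d)$ bits suffice. The proof bounds the information in an arbitrary message by the spectral norm of an average of projectors. The same method shows that one-pass PCA with memory between nearly linear and $d^{2-\Omega(1)}$ bits has sample complexity $\Theta(d\lambda^{-2}\log d)$, compared with $\Theta(d\lambda^{-2})$ for batch PCA.

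## 1 Introduction

Principal component analysis (PCA) is often applied to data that cannot be stored in one place. The observations may be divided among nodes with limited bandwidth, or they may arrive in a stream. In both cases one would like to work with summaries about as large as the answer, a $d\times r$ matrix, and avoid the $d\times d$ covariance matrix.

For distributed data, the usual solution is to estimate locally and aggregate once [1–4]. It matches centralized PCA provided that the data are not divided too finely. For streaming data, the usual solutions are variants of the power method [5–7]. Their sample size requirements exceed that of batch PCA by at least a factor $\log d$. Both limitations are known for particular algorithms. To our knowledge, it has remained open whether either is forced by the resource constraint. This paper shows that both are.

Our upper bounds use the aggregation step in the analysis of shared subspaces by Zheng and Tang [4]. They aggregate subspaces by averaging their projectors, and they use the spectral norm of such an average to measure whether the subspaces have a direction in common. Common directions survive the averaging, while the others are damped.

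A similar measure appears in our lower bounds for a different family of subspaces, namely those drawn from the *posterior distribution* at one node. If their average projector is small, the node cannot tell which part of its covariance matrix matters. It must then spread its bits over the whole matrix. The following theorem makes this precise for every encoding.

**Theorem 1.** *Let $1\le r\le d/4$. Let $P$ be a random orthogonal projector of rank $r$ on $\mathbb R^d$, and let $S$ be a random symmetric matrix with $\mathbb E\|S\|^2<\infty$. Suppose $(OPO^\top,OSO^\top)$ has the law of $(P,S)$ for every $O\in SO(d)$. Let $M$ take at most $2^B$ values and be conditionally independent of $P$ given $S$. Define $\Pi(S)=\mathbb E[P\mid S]$. Then*
$$\mathbb E\big\|\mathbb E[(I-P)SP\mid P,M]\big\|_F^2\le \frac{180B}{d}\,\mathbb E\big[\|S\|^2\,\|\Pi(S)\|\big].\tag{1.1}$$

In PCA, the left side is proportional to the Fisher information that the message $M$ carries about $P$. The factor $\|\Pi(S)\|$ always lies between $r/d$ and $1$. We show that it has order $1/d$ all the way up to the BBP threshold [8]. This gives a lower bound that is stronger, by a factor of $d$, than the one obtained by counting parameters.

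Section 2 gives the minimax risk of one-round PCA, and Section 3 treats streaming PCA. Each ends with a comparison to earlier work. Section 4 discusses what remains open. All proofs are in the appendices.

### 1.1 Notation

We write $|x|$ for the Euclidean norm, $\|\cdot\|$ and $\|\cdot\|_F$ for the spectral and Frobenius norms, and $[A,C]=AC-CA$. The projector onto a subspace $F$ is $P_F$. Haar measure on $SO(d)$ is $\mu$, and the uniform law on the unit sphere is $\sigma$. Relative entropy is $\mathrm{KL}$, mutual information is $I(\cdot\,;\cdot)$, and $\mathcal L(Y\mid Z)$ is a conditional law. The positive constants $c,C$, and those implicit in $\lesssim$ and $\asymp$, depend only on the quantities $r,\lambda_0,\varepsilon$ in Assumption 1.

## 2 One-Round Distributed PCA

**Definition 1 (One-round protocol).** Node $i\in\{1,\dots,m\}$ holds a $d\times n$ matrix $X_i$. All $mn$ columns are independent $\mathcal N(0,\Sigma)$ vectors, where $\Sigma=I+\lambda P$ and $P$ is an unknown projector of rank $r$. Each node sends $B$ bits, computed from its own data and from public randomness. A server outputs a rank-$r$ projector $\hat P$, computed from the messages and the public randomness. There is no restriction on computation. The minimax risk is
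$$\mathcal R(B)=\inf_{\text{protocols}}\ \sup_P\ \mathbb E\|\hat P-P\|_F^2 .$$

Write $S_i=X_iX_i^\top-nI$. We call the model *subcritical* if $\lambda\le(1-\varepsilon)\sqrt{d/n}$ and *supercritical* if $\lambda\ge(1+\varepsilon)\sqrt{d/n}$. Both terms refer to one node. The pooled data may be very informative in either case.

The upper bounds are attained by the following procedure. All its auxiliary random variables are public and independent, with fresh copies for each use.

**Algorithm 1 (Local summaries and aggregation).**

1. Node $i$ sends a message from which the server forms a matrix $Y_i$.
   - **(a) Supercritical case.** Fix a Frobenius $\delta$-net of the rank-$r$ projectors and conjugate it by a Haar orthogonal matrix. The node sends the element $Y_i$ nearest to the leading rank-$r$ projector $\hat P_i$ of $S_i$.
   - **(b) Subcritical case, $n\le d$.** For each of its first $k=\min(n,\lfloor B/d\rfloor)$ observations $x$, the node sends $\operatorname{sign}\langle\psi_l,x\rangle$ for $l\le d$, where $\psi_l\sim\mathcal N(0,I)$. The server forms $y=d^{-1/2}\sum_l\operatorname{sign}\langle\psi_l,x\rangle\,\psi_l$. The matrix $Y_i$ is the average of the $k$ matrices $yy^\top$.
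   - **(c) Subcritical case, $n>d$.** Put $W_i=S_i/(d\sqrt n)$ and $k=\lfloor B/2\rfloor$. For $l\le k$, let $\Psi_l$ be standard Gaussian in the Euclidean space of symmetric matrices, and let $T_l$ have density $(1+t)^{-2}$ on $(0,\infty)$. The node sends the signs and indicators that appear in
   $$Y_i=\frac{\sqrt{\pi/2}}{k}\sum_{l\le k}(1+T_l)^2\,\mathbf 1\{T_l<\|W_i\|_F\}\operatorname{sign}\langle\Psi_l,W_i\rangle\,\Psi_l .$$
2. The server outputs the projector onto the $r$ leading eigenvectors of $m^{-1}\sum_iY_i$.

### 2.1 Theoretical results

**Assumption 1.** The rank $r$ and the numbers $\lambda_0\ge1$ and $\varepsilon\in(0,1)$ are fixed. We have $0<\lambda\le\lambda_0$, and $d$ exceeds a constant depending only on $r,\lambda_0,\varepsilon$.

No relation among $m$, $n$ and $d$ is assumed, and $\lambda$ may be arbitrarily small.

**Theorem 2.** *Suppose Assumption 1 holds.*

*(a) In the subcritical case, for all $m,n\ge1$ and $B\ge d$,*
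$$\mathcal R(B)\asymp\min\Big\{1,\ \frac{d}{mn\lambda^2}\max\Big\{1,\frac{d\min(n,d)}{B}\Big\}\Big\}.$$
*The lower bound holds for every $B\ge1$.*

*(b) In the supercritical case, for all $m\ge1$ and $B\ge Cd\log(2+n\lambda^2/d)$,*
$$\mathcal R(B)\asymp\frac{d}{mn\lambda^2}.$$

**Remark 1.** Fix the total sample size $N=mn$, and suppose the centralized risk $d/(N\lambda^2)$ tends to zero. Theorem 2 locates the critical number of nodes, including its constant:
$$m_*=N\lambda^2/d.$$
For $m\le m_*/(1+\varepsilon)^2$, averaging projectors attains the centralized rate. For $m\ge m_*/(1-\varepsilon)^2$, every one-round protocol with that rate needs order $d\min(n,d)$ bits per node. This is the number of entries in the data matrix or in the covariance matrix, whichever is smaller.

**Remark 2.** The transition is abrupt. Take $n=d$ and $B=Cd$. The minimax risk has order $1/m$ when $\lambda=1.1$, and order $\min(1,d/m)$ when $\lambda=0.9$. The centralized risk has order $1/m$ in both cases.

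### 2.2 Related works

Projector averaging was analyzed by Fan, Wang, Wang and Zhu [2], and its row-wise limit theory is due to Zheng and Tang [4]. Alignment-based methods appear in [1, 3], and a recent refinement of the one-round upper bounds is in [9]. The upper bound in Theorem 2(b) follows by combining the symmetry argument of [2] with known eigenvector limits and a quantizer. The new part of the theorem is (a).

The negative results in [1, 2] concern specific aggregation rules. Multi-round algorithms were developed in [1, 10] to relax the restriction on the number of nodes. Theorem 2 shows that, with short messages, additional rounds are necessary beyond $m_*$.

General lower bounds for distributed estimation [11, 12] typically inflate the risk by the number of parameters divided by $B$. Here that factor is $d/B$, which gives nothing once $B\ge d$. We follow Barnes, Han and Özgür [12] in expressing Fisher information through a conditional score and then applying a van Trees argument. Their bound holds at each parameter value. Our additional factor comes from averaging over the parameter.

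Quadratic lower bounds are known for other tasks, including finding one correlated pair of coordinates [13] and building mergeable PCA summaries for adversarial inputs [14]. Dudeja and Hsu [15] prove communication and memory bounds for tensor PCA. These results do not give the rate or the threshold in Theorem 2.

The main external tool behind Theorem 1 is the Brascamp–Lieb inequality on $SO(d)$ of Barthe, Cordero-Erausquin, Ledoux and Maurey [16]. We use its entropy form, following [17], and include a proof.

## 3 Streaming PCA

Let $x_1,\dots,x_N$ be independent $\mathcal N(0,I+\lambda vv^\top)$ vectors with $|v|=1$. A *one-pass algorithm with $B$ bits of memory* maintains a state $s_j=F_j(s_{j-1},x_j,R)\in\{0,1\}^B$ and outputs a unit vector $\hat v=F(s_N,R)$. The maps are arbitrary measurable functions. The random seed $R$ is not charged to memory. In this section Assumption 1 is in force with $r=1$ and $\varepsilon=1/2$.

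**Theorem 3.** *If $v\sim\sigma$, every one-pass algorithm with $B$ bits of memory satisfies*
$$\mathbb E\langle\hat v,v\rangle^2\le\frac{d+B}{d^2}\,\exp\Big\{C\Big(1+\frac{N\lambda^2}{d}\Big)\Big\}.$$

The block power method [5, 6] gives a matching upper bound. We record a version with no further logarithms in the sample size.

**Proposition 1.** *There is a one-pass algorithm with $B\le Cd\log(d/\lambda)$ and $N\le Cd\lambda^{-2}\log d$ such that $\mathbb E\langle\hat v,v\rangle^2\ge1/2$ for every $v$.*

**Remark 3.** Fix $a>0$ and suppose $Cd\log(d/\lambda)\le B\le d^{2-a}$. For large $d$, the sample size needed to reach $\mathbb E\langle\hat v,v\rangle^2\ge1/2$ has order
$$d\lambda^{-2}\log d,$$
with constants that also depend on $a$. To reach this accuracy with the batch sample size $O(d\lambda^{-2})$, an algorithm needs $\Omega(d^2)$ bits.

### 3.1 Related works

Mitliagkas, Caramanis and Jain [5] obtained linear-memory guarantees in this model that match the batch sample size up to logarithmic factors; see also [6, 7]. Ben Arous, Gheissari and Jagannath [18] show that a logarithmic factor is necessary for online stochastic gradient descent. Logarithmic lower bounds on adaptivity are known for matrix-vector queries [19] and, up to a $\log\log$ factor, for linear measurements [20]. The idea of bounding the geometric growth of information about a spike comes from [19]. Theorem 3 establishes such a growth bound for arbitrary nonlinear memory states.

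Memory-sample lower bounds for unrestricted algorithms are known for parity learning [21] and for high-accuracy linear regression [22]. Theorem 3 concerns constant accuracy in a noisy model.

## 4 Discussion

Averages of projectors govern both sides of the transition. Above it, the local estimates share a direction, and averaging recovers that direction. Below it, the posterior subspaces at a node share no direction, and Theorem 1 turns this into a limit on every message.

The lower bounds apply to any class of distributions that contains the Gaussian spiked model. Our upper bounds use that model and public randomness. We have not treated the critical window, diverging spikes, or the exact rate for budgets smaller than those in Theorem 2. Protocols that revisit the same data over several rounds or passes also remain open, because the proof of Theorem 3 uses fresh observations at each step.

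## A Proofs of Main Results

We use standard Gaussian comparison, concentration and singular value bounds [23]. We also use the following covariance bound from [23]. For independent, identically distributed vectors $y_j\in\mathbb R^d$ with sub-Gaussian norm $O(1)$, the error $\Delta=N^{-1}\sum_{j\le N}y_jy_j^\top-\mathbb Ey_1y_1^\top$ satisfies
$$\mathbb E\|\Delta\|^2\lesssim d/N+(d/N)^2.\tag{A.1}$$
The same bound holds for $\|\Delta\|^2$ with probability at least $1-2e^{-d}$.

### A.1 Proof of Theorem 1

For a law $Q$ on $SO(d)$ and a subspace $F$, let $Q_F$ be the law of the restriction $O|_F$ when $O\sim Q$. The next lemma is proved in Section B.1.

**Lemma A.1** (after [16, 17]). *For every law $Q$ on $SO(d)$ and every finite measure $\omega$ on subspaces of $\mathbb R^d$,*
$$\int\mathrm{KL}(Q_F\|\mu_F)\,d\omega(F)\le2\Big\|\int P_F\,d\omega(F)\Big\|\,\mathrm{KL}(Q\|\mu).$$

We also need a bound on means. Let $V$ be a random $D\times k$ matrix with orthonormal columns, where $D\ge3d/4$ and $k\le d/4$. Then
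$$\|\mathbb EV\|_F^2\le\frac{18}{d}\,\mathrm{KL}(\mathcal L(V)\,\|\,\text{uniform}).\tag{A.2}$$
To see this, write a standard Gaussian $D\times k$ matrix as $G=V_0(G^\top G)^{1/2}$. The factors are independent, $V_0$ is uniform, and $\mathbb E(G^\top G)^{1/2}=aI$ with $a\ge\sqrt D-\sqrt k\ge\sqrt d/3$. Jensen's inequality gives $\mathbb Ee^{\langle Y,V_0\rangle}\le e^{\|Y\|_F^2/(2a^2)}$. The variational formula for entropy, with $Y=a^2\mathbb EV$, now gives (A.2).

**Separating the rotation.** Draw $O\sim\mu$ independently of $(P,S,M)$. Put $P_0=O^\top PO$ and $S_0=O^\top SO$. By invariance, $(P_0,S_0)$ has the law of $(P,S)$ and is independent of $O$. Also, $M$ is independent of $P_0$ given $(O,S_0)$. It follows that $P_0$ is independent of $(O,M)$ given $S_0$. Hence
$$Q:=\mathcal L(O\mid S_0,M)=\mathcal L(O\mid S_0,P_0,M),\qquad \mathbb E[\mathrm{KL}(Q\|\mu)\mid S_0]\le B.\tag{A.3}$$
The inequality holds because its left side is a mutual information with $M$.

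**Reducing to entropies.** Let $Z_0=(I-P_0)S_0P_0$. Denote its nonzero singular values by $s_l$ and its left singular vectors by $z_l$. There are at most $r$ of them, and each $z_l$ is orthogonal to the range of $P_0$. We have $(I-P)SP=(OZ_0)(OP_0)^\top$.

Let $\mathcal G$ be generated by $(S_0,P_0,OP_0,M)$. It determines $(P,M)$. By Jensen's inequality, the left side of (1.1) is at most
$$\mathbb E\sum_ls_l^2\,\big|\mathbb E[Oz_l\mid\mathcal G]\big|^2=\mathbb E\int_0^{\|S_0\|^2}\sum_{l:\,s_l^2>t}\big|\mathbb E[Oz_l\mid\mathcal G]\big|^2\,dt.$$
Let $F_t$ be spanned by the range of $P_0$ and the vectors $z_l$ with $s_l^2>t$. Under $\mu$ and given $OP_0$, the corresponding vectors $Oz_l$ form a uniform frame in a space of dimension $d-r$. By (A.2) and the chain rule for entropy, the last display is at most
$$\frac{18}{d}\,\mathbb E\int_0^{\|S_0\|^2}\mathrm{KL}(Q_{F_t}\|\mu_{F_t})\,dt.\tag{A.4}$$

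**Averaging the projectors.** Since $Z_0=S_0P_0-P_0S_0P_0$,
$$\int_0^{\|S_0\|^2}P_{F_t}\,dt=\|S_0\|^2P_0+Z_0Z_0^\top\preceq3\|S_0\|^2P_0+2S_0P_0S_0.$$
Condition on $(S_0,M)$. This fixes $Q$, and $P_0$ retains its law given $S_0$. The conditional mean of the right side therefore has norm at most $5\|S_0\|^2\|\Pi(S_0)\|$. Apply Lemma A.1 to (A.4), and then use (A.3). This gives (1.1), with constant $18\cdot2\cdot5=180$. ∎

### A.2 Proof of Theorem 2

Put $\tau=\lambda/(1+\lambda)$. As a function of $P$, the likelihood at one node is proportional to $\exp\{\tau\operatorname{tr}(PS)/2\}$, where $S=XX^\top-nI$. Thus $S$ is sufficient, and any message is conditionally independent of $P$ given $S$. The next lemma is proved in Section B.2.

**Lemma A.2.** *Suppose the model is subcritical and $P$ is uniform. Then $\mathbb E\|S\|^4\lesssim d^2(n+d)^2$. There is an event $\mathcal E$, determined by the spectrum of $S$, with $\mathbb P(\mathcal E^c)\le Ce^{-cd}$, on which*
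$$\|\Pi(S)\|\le C/d.$$
*If $P=vv^\top$ with $v\sim\sigma$, then on $\mathcal E$ the posterior of $v$ is at most $C$ times the law of the direction of a $\mathcal N(0,\Gamma_S)$ vector. Here $I/9\preceq\Gamma_S\preceq CI$ and $\Gamma_{OSO^\top}=O\Gamma_SO^\top$.*

**Lower bounds.** Give $P$ the uniform prior and condition on the public randomness. Let $M_i$ be the messages. Define
$$\bar Z_i=\mathbb E[(I-P)S_iP\mid P,M_i],\qquad J_i=\mathbb E\|\bar Z_i\|_F^2,\qquad \mathcal R=\mathbb E\|\hat P-P\|_F^2.$$
Given $P$, the $\bar Z_i$ are independent and centered.

For a skew-symmetric $A$, let $D_A$ denote differentiation at $t=0$ along $e^{tA}Pe^{-tA}$. Let $q(P)$ be the probability of a fixed transcript. It is smooth, and it is positive unless it vanishes identically. Put $\phi(P)=\operatorname{tr}(\hat PP)$ for that transcript. Then
$$D_A\phi=\langle A,[\hat P,P]\rangle,\qquad D_A\log q=\frac\tau2\sum_i\langle A,\bar Z_i-\bar Z_i^\top\rangle.$$
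For the orthonormal basis $A=(e_je_k^\top-e_ke_j^\top)/\sqrt2$, $j<k$, direct multiplication gives $\sum_A[A,[A,P]]=rI-dP$. Hence $\sum_AD_A^2\phi=r^2-d\phi$.

The prior is rotation invariant, so $D_A(qD_A\phi)$ integrates to zero. Summing over $A$ and over transcripts yields
$$d\,\mathbb E\phi-r^2=\frac\tau2\,\mathbb E\Big\langle[\hat P,P],\sum_i(\bar Z_i-\bar Z_i^\top)\Big\rangle.$$
Now $\mathbb E\phi=r-\mathcal R/2$ and $\|[\hat P,P]\|_F^2=2\|(I-P)\hat PP\|_F^2\le2(r-\phi)$. By Cauchy–Schwarz, the right side is at most $\lambda(\mathcal R\sum_iJ_i/2)^{1/2}$. If $\mathcal R\le r$, the left side is at least $dr/4$. Therefore
$$\mathcal R\ge\min\Big\{r,\ \frac{d^2r^2}{8\lambda^2\sum_iJ_i}\Big\}.\tag{A.5}$$

In all cases $J_i\le\mathbb E\|(I-P)S_iP\|_F^2\le(1+\lambda)ndr$. This proves the lower bound in (b).

In the subcritical case, Lemma A.2 and Cauchy–Schwarz on $\mathcal E^c$ give $\mathbb E[\|S\|^2\|\Pi(S)\|]\lesssim n+d$. Theorem 1 then gives
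$$J_i\lesssim\min\{nd,\ B(n+d)/d\}.$$
Since $nd/(n+d)\asymp\min(n,d)$, substitution in (A.5) proves the lower bound in (a).

**The aggregation step.** Suppose $\hat P$ is a leading rank-$r$ projector of $\alpha I+\beta P+\Delta$, with $\beta>0$. Its optimality gives $\frac\beta2\|\hat P-P\|_F^2\le\langle\Delta,\hat P-P\rangle$. Hence
$$\|\hat P-P\|_F^2\le4\beta^{-2}\min\{\|\Delta\|_F^2,\ 2r\|\Delta\|^2\}.\tag{A.6}$$
We apply this with $\Delta=m^{-1}\sum_i(Y_i-\mathbb EY_i)$. The loss is also always at most $2r$.

**Algorithm 1(a).** Here $d/n\le\lambda_0^2$. Applied at one node, (A.1) and (A.6) give
$$\mathbb E\|\hat P_1-P\|_F^2\lesssim d/(n\lambda^2).\tag{A.7}$$
We claim that $\mathbb E\operatorname{tr}(\hat P_1P)\ge c$. This follows from (A.7) when $n\lambda^2/d$ exceeds a large constant. Otherwise, by passing to subsequences, it suffices to consider $d\to\infty$ with $d/n\to\gamma\in[0,\lambda_0^2]$ and $\lambda\sqrt{n/d}\to\vartheta\in(1,\infty)$. The known eigenvector limit is
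$$r^{-1}\operatorname{tr}(\hat P_1P)\longrightarrow\frac{1-\vartheta^{-2}}{1+\sqrt\gamma/\vartheta}>0\quad\text{in probability}.$$
For $\gamma>0$, this is the Gaussian case of [24]. For $\gamma=0$, write $X=\Sigma^{1/2}G$. Up to a vanishing error in spectral norm, $S/\sqrt{nd}$ equals $\vartheta P+(GG^\top-nI)/\sqrt{nd}$. The second summand is orthogonally invariant, has a semicircular limit [28], and has norm tending to $2$. By [25], the sum has $r$ separated outliers with limiting squared overlap $1-\vartheta^{-2}$. This proves the claim.

Take $\delta=c_1\sqrt{d/(n\lambda^2)}$ with $c_1$ small. A $\delta$-net with at most $(C/\delta)^{dr}$ elements exists, so the stated budget suffices.

The law of $Y_1$ is invariant under conjugation by every orthogonal matrix that commutes with $P$. Thus $\mathbb EY_1=\alpha I+\beta P$, where
$$\beta\ge r^{-1}\mathbb E\operatorname{tr}(Y_1P)-\frac r{d-r}\ge c.$$
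By independence and (A.7),
$$\mathbb E\|\Delta\|_F^2\le m^{-1}\mathbb E\|Y_1-P\|_F^2\lesssim d/(mn\lambda^2).$$
Now (A.6) completes part (b) of the theorem.

**Algorithm 1(b).** Write $x=\Sigma^{1/2}g$ and $u=x/|x|$. Given $x$, the vector $y$ has the law of $\rho u+\xi$. Here $\xi\sim\mathcal N(0,I-uu^\top)$, and $\rho=d^{-1/2}\sum_l|g'_l|$ for an independent standard Gaussian $g'\in\mathbb R^d$. Consequently
$$\mathbb Eyy^\top=I+\tfrac2\pi(d-1)\,\mathbb Euu^\top.$$
For any $a\in\mathbb R^d$, we have $\rho|\langle u,a\rangle|\le\big|\langle|g'|g/|g|,\Sigma^{1/2}a\rangle\big|$. The vector $|g'|g/|g|$ is standard Gaussian, so $y$ has sub-Gaussian norm $O(1)$.

By symmetry, $\mathbb Eyy^\top=\alpha I+\beta P$. Choose coordinates in which $P$ is diagonal, with $P_{11}=1$ and $P_{dd}=0$. Put $T=|x|^2-x_1^2$. Dropping $\lambda g_1^2$ from the denominator of $u_d^2$ and exchanging $g_1$ with $g_d$ gives $\mathbb Eu_d^2\le\mathbb E[g_1^2/(T+g_1^2)]$. Therefore
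$$\mathbb Eu_1^2-\mathbb Eu_d^2\ge\mathbb E\frac{\lambda g_1^2T}{(T+(1+\lambda)g_1^2)(T+g_1^2)}\gtrsim\frac\lambda d.$$
Thus $\beta\gtrsim\lambda$. By (A.1), (A.6) and $\lambda\le\lambda_0$, the risk is at most $C\min\{1,d/(mk\lambda^2)\}$. Since $k\asymp\min(n,B/d)$, this is the required bound for $n\le d$.

**Algorithm 1(c).** For one summand, put $w=(1+T)^2\mathbf 1\{T<\|W\|_F\}$. Then $\mathbb E[w\mid W]=\|W\|_F$. Moreover,
$$\mathbb Ew^2\le\mathbb E(1+\|W\|_F)^3\lesssim1,$$
by Lemma A.2 and the bound $\|W\|_F\le\|S\|/\sqrt{nd}$.

Decompose $\Psi=gW/\|W\|_F+\Psi^\perp$ along $W$ and its orthogonal complement. The summand minus $W$ equals
$$\big(\sqrt{\pi/2}\,w|g|-\|W\|_F\big)\frac{W}{\|W\|_F}+\sqrt{\pi/2}\,w\operatorname{sign}(g)\,\Psi^\perp.$$
Given the data, the first terms are independent and centered. Their average over all $mk$ summands has mean squared Frobenius norm $O(1/(mk))$.

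Given the data and all the variables $w,g$, the average of the second terms is a centered Gaussian matrix. Its covariance is at most $\frac\pi2(mk)^{-2}\sum w^2$ times the identity. Its mean squared spectral norm is therefore $O(d/(mk))$.

Finally, $m^{-1}\sum_iW_i$ has mean $\beta P$ with $\beta=\lambda\sqrt n/d$. By (A.1), its mean squared deviation in spectral norm is $O(1/(md))$. So (A.6) bounds the risk by a constant times
$$\frac{d^2}{n\lambda^2}\Big(\frac d{mB}+\frac1{md}\Big)=\frac d{mn\lambda^2}\Big(\frac{d^2}B+1\Big).$$
This is the required bound for $n>d$. ∎

### A.3 Proof of Theorem 3

Once part of the stream has been read, the law of $v$ given the state is no longer uniform. The next lemma allows an arbitrary prior. It is proved in Section B.3.

**Lemma A.3.** *Let $v\sim\nu$ with $K=\mathrm{KL}(\nu\|\sigma)<\infty$. Let $X$ consist of $n$ observations from $\mathcal N(0,I+\lambda vv^\top)$, where $\lambda\le\frac12\sqrt{d/n}$. If $M$ is a function of $X$ with at most $2^B$ values, then*
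$$\mathbb E\,\mathrm{KL}(\mathcal L(v\mid M)\|\sigma)\le C(1+K+B/d).$$

Condition on the seed. Divide the stream into blocks of length $n=\lfloor d/(4\lambda^2)\rfloor$, padding the last block with unused observations. There are $T\le1+8N\lambda^2/d$ blocks.

Let $K_t$ be the mutual information between $v$ and the state after $t$ blocks, so that $K_0=0$. Given $v$, the next block is independent of the current state. Apply Lemma A.3 conditionally on that state and average. Forgetting the old state cannot increase information, so
$$K_{t+1}\le C(1+K_t+B/d).$$
Taking $C\ge1$, induction gives $K_T\le(2C)^T(1+B/d)$.

For a fixed unit vector $u$, the even moments of $\sqrt d\langle u,v\rangle$ are at most those of a standard normal variable. Hence $\mathbb Ee^{d\langle u,v\rangle^2/4}\le\sqrt2$. The variational formula for entropy gives
$$\tfrac d4\,\mathbb E\langle\hat v,v\rangle^2\le K_T+\tfrac12,$$
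and the theorem follows. ∎

### A.4 Proof of Proposition 1

Use $T=\lceil\log_2(10\sqrt d)\rceil$ blocks of length $n=\lceil Ld/\lambda^2\rceil$, where $L\ge\lambda_0^2$ is a large constant. Start from $u_0\sim\sigma$. Let $u_{t+1}$ be the direction of
$$(\hat\Sigma_t-I)u_t=\lambda\langle v,u_t\rangle v+e_t,$$
where $\hat\Sigma_t$ is the sample covariance of the next block. Given the past, $\mathbb E\langle v,e_t\rangle^2\le C/n$. Also $|e_t|\le C\lambda/\sqrt L$ with probability at least $1-2e^{-d}$.

Put $a_t=|\langle v,u_t\rangle|$. If the bound on $|e_t|$ holds and $|\langle v,e_t\rangle|\le\lambda a_t/2$, then
$$a_{t+1}\ge c\sqrt L\,a_t\sqrt{1-a_{t+1}^2}.$$
For large $L$, this implies $a_{t+1}\ge\min(2a_t,0.9)$. By Chebyshev's inequality, the step fails with conditional probability at most $C/(Lda_t^2)+2e^{-d}$.

We have $a_0\ge0.1/\sqrt d$ with probability at least $0.9$. On that event, the probabilities of a first failure sum to at most $C/L+CT/d$, which is below $0.1$. Thus $a_T\ge0.9$ with probability at least $0.8$, and $\mathbb Ea_T^2\ge0.64$.

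Only $u_t$ and one running sum are stored. With $C\log(d/\lambda)$ bits per coordinate, rounding changes each $e_t$ by at most $\lambda/d^2$, and overflow has probability $o(1)$. These errors leave $\mathbb Ea_T^2\ge1/2$. ∎

## B Important Technical Lemmas

### B.1 Proof of Lemma A.1

We may assume that $Q$ has a density $f$ with finite entropy $\operatorname{Ent}f=\int f\log f\,d\mu$. Let $K_F$ be the subgroup of $SO(d)$ that fixes $F$ pointwise, and put
$$f_F(O)=\int_{K_F}f(Ok)\,dk.$$
The restriction $O|_F$ identifies the coset $OK_F$. Hence $\mathrm{KL}(Q_F\|\mu_F)=\operatorname{Ent}f_F$.

First suppose $f$ is smooth and positive. Define the skew-symmetric matrix $\nabla f(O)$ by $\langle\nabla f(O),A\rangle=\frac d{dt}f(Oe^{tA})|_{t=0}$, and set $\mathcal I(f)=\int\|\nabla f\|_F^2/f\,d\mu$.

The map $\pi_FA=A-(I-P_F)A(I-P_F)$ is the orthogonal projection onto the complement of the Lie algebra of $K_F$. It commutes with conjugation by $K_F$. It also satisfies
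$$\|\pi_FA\|_F^2\le2\|AP_F\|_F^2=2\operatorname{tr}(A^\top AP_F).$$
Since $f_F$ is constant on cosets,
$$\nabla f_F(O)=\pi_F\nabla f_F(O)=\int_{K_F}k\,[\pi_F\nabla f(Ok)]\,k^\top dk.$$
Cauchy–Schwarz gives $\mathcal I(f_F)\le\int\|\pi_F\nabla f\|_F^2/f\,d\mu$. Integrating over $F$,
$$\int\mathcal I(f_F)\,d\omega\le2\Big\|\int P_F\,d\omega\Big\|\,\mathcal I(f).\tag{B.1}$$

For general $f$, let $H_t$ be the heat semigroup on $SO(d)$. The density $H_tf$ is smooth and positive for $t>0$. The semigroup commutes with right translations, so $H_t(f_F)=(H_tf)_F$. Since $SO(d)$ is compact and connected, de Bruijn's identity gives $\operatorname{Ent}f=\int_0^\infty\mathcal I(H_tf)\,dt$, and likewise for $f_F$. Apply (B.1) to $H_tf$ and integrate in $t$. ∎

### B.2 Proof of Lemma A.2

Let $b_1\ge\dots\ge b_d$ be the eigenvalues of $H=\tau S/d$. The threshold enters through the following lemma, proved in Appendix C.

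**Lemma B.1.** *In the subcritical case, $\mathbb E\|S\|^4\lesssim d^2(n+d)^2$. There is a constant $\eta\in(0,1]$ such that, with probability at least $1-Ce^{-cd}$,*
$$\|H\|\le4\qquad\text{and}\qquad\sum_{j=r}^d\frac1{b_1+\eta-b_j}\ge d.\tag{B.2}$$

Let $\mathcal E$ be the event (B.2), and fix $S$ in it. Write $P=\sum_{l\le r}u_lu_l^\top$, where the frame $(u_l)$ is uniform under the prior. Given $S$ and $u_2,\dots,u_r$, the vector $u_1$ lies on the unit sphere of a space of dimension $D=d-r+1$. Its density there is proportional to $\exp(d\,w^\top H'w/2)$, where $H'$ is the compression of $H$ to that space.

By interlacing and (B.2), $\operatorname{tr}(zI-H')^{-1}$ is at least $d$ at $z=b_1+\eta$. It is at most $d$ at $z=b_1+1$. Choose $z$ between these values so that $\Gamma=(zI-H')^{-1}$ has trace $d$. Then $I/9\preceq\Gamma\preceq I/\eta$.

We compare the conditional law of $u_1$ with an angular Gaussian law, as in the rejection sampler of [26]. Let $\alpha$ be the law of $w=\Gamma^{1/2}\xi/|\Gamma^{1/2}\xi|$, where $\xi\sim\mathcal N(0,I_D)$. Put $q=d\,w^\top\Gamma^{-1}w$. The conditional density of $u_1$ is proportional to $e^{-q/2}$, and the density of $\alpha$ is proportional to $q^{-D/2}$. Their ratio is $\rho(q)/\mathbb E_\alpha\rho(q)$, where
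$$\rho(q)=(q/D)^{D/2}e^{-(q-D)/2}\le1.$$

Under $\alpha$, we have $q=d|\xi|^2/(\xi^\top\Gamma\xi)$. The variables $|\xi|^2$ and $\xi^\top\Gamma\xi$ have means $D$ and $d$, and variances $O(d)$. So $|q-D|\le C\sqrt d$ with probability at least $1/2$, and on that event $\rho(q)\ge c$. The conditional law of $u_1$ is therefore at most $C\alpha$.

For a unit vector $a$ in the compressed space,
$$\mathbb E_\alpha\langle w,a\rangle^2\le9\,\mathbb E\frac{\langle\xi,\Gamma^{1/2}a\rangle^2}{|\xi|^2}\le\frac9{\eta D}.$$
Averaging over $u_2,\dots,u_r$ and using exchangeability gives $\|\Pi(S)\|\le C/d$. For $r=1$ there is no compression, and we take $\Gamma_S=\Gamma$. ∎

### B.3 Proof of Lemma A.3

The proof couples the posterior under $\nu$ with a Gaussian law that is equivariant in $S$. Lemma A.1 applies to the Gaussian law, and the cost of the coupling is $O(K+1)$.

**Comparison with a Gaussian direction.** Let $\mathbb P$ and $\mathbb P_0$ be the laws of $(v,S)$ under the priors $\nu$ and $\sigma$. Unmarked expectations are under $\mathbb P$. Let $\pi_S$ be the posterior under $\mathbb P_0$. The chain rule gives
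$$K=\mathrm{KL}(\mathbb P^S\|\mathbb P_0^S)+\mathbb E\,\mathrm{KL}(\mathcal L(v\mid S)\|\pi_S).\tag{B.3}$$
Set $\Gamma_S=I$ outside $\mathcal E$, and let $\alpha_S$ be the law of the direction of $\mathcal N(0,\Gamma_S)$. The function $\log(d\pi_S/d\alpha_S)$ is at most $C$ on $\mathcal E$ and at most $\tau\|S\|$ otherwise.

The spectrum of $S$ has the same law under every prior. Lemma A.2 and the bound $\lambda^2n\le d$ therefore give $\mathbb E[\tau\|S\|\mathbf 1_{\mathcal E^c}]\le C$. Hence
$$\mathbb Ek(S)\le K+C,\qquad\text{where } k(S)=\mathrm{KL}(\mathcal L(v\mid S)\|\alpha_S).\tag{B.4}$$

**Coupling.** Put $s=1/18$. Given $S$, consider the product law $\mathcal N(0,\Gamma_S-sI)\otimes\mathcal N(0,sI)$. Given $(v,S)$, draw $(g',\xi)$ from this law conditioned on $g'+\xi$ having direction $v$.

Given $S$ alone, the law of $(g',\xi)$ then has relative entropy $k(S)$ with respect to the product law. By the chain rule, $k(S)=k_1(S)+k_2(S)$, where $k_1$ is the contribution of $g'$ and $k_2$ is that of $\xi$ given $g'$.

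Talagrand's inequality [27] states that a law with relative entropy $k$ with respect to $\mathcal N(0,\Gamma)$ can be coupled to it with mean squared distance at most $2\|\Gamma\|k$. We can thus construct $g$ with
$$\mathcal L(g\mid S)=\mathcal N(0,\Gamma_S-sI),\qquad\mathbb E[|g-g'|^2\mid S]\le Ck_1(S).$$
Choose $g$ independent of $\xi$ given $(S,g')$. By sufficiency, we may take all these variables to be independent of $M$ given $S$.

Put $\zeta=\xi+g'-g$, so that $v$ is the direction of $g+\zeta$. For any random vector $\xi_*$ and fixed $h$,
$$\mathrm{KL}(\mathcal L(\xi_*+h)\|\mathcal N(0,sI))\le2\,\mathrm{KL}(\mathcal L(\xi_*)\|\mathcal N(0,sI))+|h|^2/s.$$
This follows by expanding the Gaussian log density and using $|\mathbb E\xi_*|^2\le2s\,\mathrm{KL}(\mathcal L(\xi_*)\|\mathcal N(0,sI))$. Together with (B.4), it gives
$$\mathbb E\,\mathrm{KL}(\mathcal L(\zeta\mid S,g',g)\|\mathcal N(0,sI))\le C(K+1).\tag{B.5}$$

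**Averaging the projectors.** Draw $O\sim\mu$ independently of everything else. Put $S_0=O^\top SO$ and $g_0=O^\top g$. Given $(S_0,O,M)$, the vector $g_0$ has law $\mathcal N(0,\Gamma_{S_0}-sI)$, which depends only on $S_0$. Thus
$$Q:=\mathcal L(O\mid S_0,M)=\mathcal L(O\mid S_0,g_0,M).$$
The bijection $(O,S)\mapsto(O,S_0)$ preserves $\mu\otimes\mathbb P_0^S$. By the chain rule and (B.3),
$$\mathbb E\,\mathrm{KL}(Q\|\mu)\le\mathbb E\,\mathrm{KL}(\mathcal L(S\mid M)\|\mathbb P_0^S)=I(S;M)+\mathrm{KL}(\mathbb P^S\|\mathbb P_0^S)\le B+K.$$
The conditional covariance of $g_0$ has bounded condition number. As in Section B.2, this gives $\|\mathbb E[g_0g_0^\top/|g_0|^2\mid S_0]\|\le C/d$. Apply Lemma A.1 with $F=\operatorname{span}(g_0)$ to obtain
$$\mathbb E\,\mathrm{KL}\big(\mathcal L(g/|g|\mid S_0,g_0,M)\,\|\,\sigma\big)\le C(B+K)/d.\tag{B.6}$$

**Conclusion.** Condition on $(S_0,g_0,M)$, which fixes $|g|$. If $(g/|g|,\zeta)$ had law $\sigma\otimes\mathcal N(0,sI)$, then the direction of $g+\zeta$ would be uniform.

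The expected relative entropy of the actual pair with respect to this product law is at most the sum of (B.6) and (B.5). This uses the chain rule, followed by convexity to condition $\zeta$ on the larger collection $(S,g',g,O,M)$. Data processing, and then convexity to remove the conditioning on $(S_0,g_0)$, give
$$\mathbb E\,\mathrm{KL}(\mathcal L(v\mid M)\|\sigma)\le C(B+K)/d+C(K+1).\qquad∎$$

## C Remaining Technical Lemmas

### C.1 Proof of Lemma B.1

Write $X=\Sigma^{1/2}G$. Let $t_1\ge\dots\ge t_d$ be its singular values, padded with zeros if $n<d$. Put
$$x_j=\frac{t_j-\sqrt n}{\sqrt d},\qquad\theta=\tau\sqrt{n/d}\le1-\varepsilon,\qquad h(x)=2\theta x+\tau x^2.$$
Then $b_j=h(x_j)$, and $h$ is increasing on $[-\sqrt{n/d},\infty)$. Let $b_+=h(1)\le3$. The vector $(x_j)$ is a $C/\sqrt d$-Lipschitz function of $G$.

**Extreme eigenvalues.** Let $g\in\mathbb R^d$ and $g'\in\mathbb R^n$ be independent standard Gaussian vectors. For $a\in\mathbb R^d$ and unit $y\in\mathbb R^n$, compare the process $a^\top Gy$ with $|a|\langle y,g'\rangle+\langle a,g\rangle$. The squared increment of the second exceeds that of the first by
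$$(|a|-|a'|)^2+2(|a||a'|-\langle a,a'\rangle)(1-\langle y,y'\rangle)\ge0.$$
Apply the Sudakov–Fernique inequality with $a=\Sigma^{1/2}u$ and $|u|=1$. Writing $p=u^\top Pu$, we get
$$\mathbb Et_1\le\max_{0\le p\le1}\big\{\sqrt{n(1+\lambda p)}+\sqrt{d(1-p)}\big\}+C\le\sqrt n+\sqrt d+C.$$
The last step holds because the function of $p$ is concave, and its derivative at zero is $(\lambda\sqrt n-\sqrt d)/2\le0$.

For the lower end, $x_d\ge-1$ if $n\le d$. If $n>d$, then $t_d$ is at least the smallest singular value of $G$, so $\mathbb P(x_d<-1-t)\le e^{-dt^2/2}$.

By Gaussian concentration, $x_*=\max_j|x_j|$ has bounded eighth moment. Since $\|S\|\le dx_*^2+2\sqrt{nd}\,x_*$, the fourth moment bound follows. Moreover, for each fixed $\eta\in(0,1]$, with probability at least $1-Ce^{-cd}$ we have $x_d\ge-2$ and $x_1\le1+\eta/5$. On this event,
$$-4\le b_d\le b_1\le b_++\eta\le4.\tag{C.1}$$

**The trace.** Define $\varphi_\eta(b)=1/\max\{b_++2\eta-b,\ \eta\}$. We claim that, for some constant $\eta\in(0,1]$ and all large $d$,
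$$\mathbb E\,\frac1d\sum_j\varphi_\eta(b_j)\ge1+2\eta,\tag{C.2}$$
uniformly over subcritical $(n,\lambda)$.

Suppose not. Then (C.2) fails along a sequence with $d\to\infty$ and $\eta\to0$. Pass to a subsequence on which $\theta$ and $\tau$ converge and $d/n\to\gamma\in[0,\infty]$. We keep the same symbols for the limits. Since $X-G$ has rank at most $r$, the spike does not affect the limiting spectral law $\nu$ of $H$. This law is supported in $(-\infty,b_+]$. Let $L=\int(b_+-b)^{-1}d\nu(b)$, with $1/0=\infty$. There are three cases.

- If $0<\gamma<\infty$, the Marchenko–Pastur law gives $L=\sqrt\gamma/\{\tau(1+\sqrt\gamma)\}$. This exceeds $1$ because $\lambda\le(1-\varepsilon)\sqrt\gamma$.
- If $\gamma=0$, then $\tau=0$, and $\nu$ is the semicircle law on $[-2\theta,2\theta]$ by [28]. Thus $L=1/\theta>1$.
- If $\gamma=\infty$, then $\theta=0$ and $\nu$ is the point mass at zero. Thus $L=1/\tau\ge1+1/\lambda_0$.

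On the other hand, $\varphi_\eta$ increases as $\eta$ decreases. The assumed failure therefore gives $\int\varphi_{\eta'}\,d\nu\le1$ for every fixed $\eta'>0$. Monotone convergence gives $L\le1$, a contradiction. This proves (C.2).

Fix this $\eta$. We have $(h')^2=4\theta^2+4\tau h$, and $\varphi_\eta$ is constant above $b_++\eta$. So $\varphi_\eta\circ h$ is $C$-Lipschitz on $[-\sqrt{n/d},\infty)$. The average in (C.2) is then a $C/d$-Lipschitz function of $G$, and it is at least $1+\eta$ with probability at least $1-Ce^{-cd}$.

On the event (C.1), we have $\varphi_\eta(b_j)\le(b_1+\eta-b_j)^{-1}$ for every $j$. Omitting the first $r-1$ terms of $\sum_j\varphi_\eta(b_j)$ costs at most $r/\eta\le\eta d$. This proves (B.2). ∎
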